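\documentclass[12pt,reqno]{amsart}

\usepackage[a4paper,margin=2.85cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,mathrsfs,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sph}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathscr A}
\newcommand{\Hopf}{\mathsf H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title[An elementary proof of the cross energy gap]
{An Elementary Proof of the Gap Theorem for the M\"obius Cross Energy}
\author{Claude}
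\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A31, 58E05; Secondary 57K10, 49Q10}
\keywords{M\"obius cross energy, Hopf link, critical-value gap, Wirtinger inequality}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of the theorem of Li and Li that a
non-split critical pair of the M\"obius cross energy in $\Sph^3$ with energy
close to $2\pi^2$ is a M\"obius image of the standard Hopf link. The proof
uses only Wirtinger's inequality, Gronwall's inequality and Fourier series.
In particular, it does not depend on the min-max theorem of Agol, Marques,
and Neves. It also removes the non-split hypothesis, and shows that every
critical pair has energy at least $2\pi^2$.
\end{abstract}

\maketitle

\section{Introduction and main theorem}\label{sec:intro}

Let $\Sph^1=\R/2\pi\Z$ and let $\Sph^3$ be the unit sphere of $\R^4$. Two
disjoint rectifiable closed curves $\gamma_1,\gamma_2:\Sph^1\to\Sph^3$ have
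M\"obius cross energy
\begin{equation}\label{eq:energy}
 E(\gamma_1,\gamma_2)=\int_0^{2\pi}\!\!\int_0^{2\pi}
 \frac{|\gamma_1'(s)|\,|\gamma_2'(t)|}{|\gamma_1(s)-\gamma_2(t)|^2}\dd s\dd t .
\end{equation}
This is the two-component analogue of O'Hara's knot energy \cite{Ohara}, and
its study goes back to Freedman, He, and Wang \cite{FHW}. The basic example is
the standard Hopf link
\[
 \Hopf=(h_1,h_2),\qquad h_1(s)=(\cos s,\sin s,0,0),\qquad
 h_2(t)=(0,0,\cos t,\sin t),
\]
for which the integrand is $1/2$ and $E(\Hopf)=2\pi^2$.

Call a pair \emph{non-split} if its components cannot be separated by a
smoothly embedded $2$-sphere. It was conjectured in \cite{FHW} that $\Hopf$
has the least energy among non-split pairs. He \cite{He} showed that the
infimum is attained and that minimizers are isotopic to $\Hopf$. The
conjecture was then settled by Agol, Marques, and Neves \cite{AMN}, using the
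min-max theory of minimal surfaces.

\begin{theorem}[Agol--Marques--Neves]\label{thm:AMN}
A non-split pair has $E\ge2\pi^2$, with equality only for the M\"obius images
of $\Hopf$, up to reparametrization.
\end{theorem}

Motivated by the gap theorem of Mondino and Nguyen for Willmore tori
\cite{MN}, Li and Li \cite{LL} recently proved that non-split pairs have no
critical value slightly above $2\pi^2$. They use a global M\"obius
normalization, a compactness theorem and Theorem \ref{thm:AMN} to bring a
critical pair close to $\Hopf$. They then compute the Hessian at $\Hopf$,
remove its eight-dimensional kernel by the implicit function theorem, and
estimate the nonlinear remainder. We give a direct proof which needs neither
Theorem \ref{thm:AMN}, nor compactness, nor a slice for the M\"obius group.

We work in the setting of \cite{LL}.

\begin{definition}
\leavevmode
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
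\item $\sA$ is the set of pairs $\Gamma=(\gamma_1,\gamma_2)$ of $H^2$ curves
$\Sph^1\to\Sph^3$ with nowhere vanishing derivatives and disjoint images.
\item $\Gamma\in\sA$ is \emph{weakly critical} if the first variation of $E$
is zero along all $H^2$ fields tangent to $\Sph^3$.
\item ${\rm G}\cdot\Hopf$ is the set of pairs
$(\Phi\circ h_1\circ\theta_1,\Phi\circ h_2\circ\theta_2)$, where $\Phi$ is an
orientation-preserving M\"obius transformation of $\Sph^3$, and
$\theta_1,\theta_2$ are $C^1$ diffeomorphisms of $\Sph^1$ of class $H^2$, of
either orientation.
\end{enumerate}
\end{definition}

The following result contains the main theorem of \cite{LL}, which is its
second assertion for non-split pairs.

\begin{theorem}\label{thm:main}
Every weakly critical pair $\Gamma\in\sA$ satisfies $E(\Gamma)\ge2\pi^2$.
Moreover, there is $\eps_0>0$ such that every weakly critical pair
$\Gamma\in\sA$ with $E(\Gamma)\le2\pi^2+\eps_0$ lies in ${\rm G}\cdot\Hopf$,
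and so has energy exactly $2\pi^2$.
\end{theorem}

The idea is to invert $\gamma_2$ about a point moving along $\gamma_1$. With
suitable parameters, the inverted curves all have length $E/\pi$. The
Euler--Lagrange equation bounds the Schwarzian derivative of $\gamma_1$ from
above in terms of their variance, which Wirtinger's inequality bounds in
terms of their length. But the Schwarzian derivative of a closed curve cannot
be small everywhere. This gives $E\ge2\pi^2$. Near equality, the integrand of
\eqref{eq:energy} is almost constant, and a Fourier argument shows that it is
exactly constant. Since the integrand is M\"obius invariant, there is no
kernel to remove.

\begin{remark}
Several ingredients are known. That critical curves are geodesics of a
conformal metric, and the Euler--Lagrange equation itself, come from
\cite{FHW} and \cite[Section~3]{He}. The function $Q$ of Section
\ref{sec:first} turns out to be twice Ahlfors' Schwarzian derivative
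\cite{Ahlfors} of the first component. The bound $\max Q\ge1$ in Proposition
\ref{prop:lower}, and the Sturm-type argument for it, are essentially the
injectivity criterion of Chuaqui and Gevirtz \cite{CG}, which extends that of
Nehari \cite{Nehari}. As in \cite{MN,LL}, the last step absorbs a small error
into a nondegenerate linear term. We prove everything that we use.
\end{remark}

\medskip
\noindent\textbf{Outline of the paper.}
Section \ref{sec:first} rewrites the Euler--Lagrange equation in terms of the
inverted curves. Section \ref{sec:bound} proves the lower bound and derives
uniform estimates when it is nearly attained. Section \ref{sec:gap} shows
that the energy density is constant and completes the proof of Theorem
\ref{thm:main}.

\section{The Euler--Lagrange equation after inversion}\label{sec:first}

In this section, we choose natural parameters on a critical pair and derive a
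scalar equation for its energy density. Throughout the paper, $\Gamma\in\sA$
is weakly critical, $\fint$ stands for $\frac1{2\pi}\int_0^{2\pi}$, and
$\lambda>0$ is defined by
\[
 E(\Gamma)=2\pi^2\lambda .
\]

A M\"obius transformation or stereographic projection $\Phi$ with conformal
factor $|\Phi'|$ satisfies
$|\Phi(p)-\Phi(q)|^2=|\Phi'(p)|\,|\Phi'(q)|\,|p-q|^2$. Hence it leaves the
integrand of \eqref{eq:energy} unchanged at every $(s,t)$. Projecting
stereographically from a point on neither curve, we replace $\Gamma$ by a
weakly critical pair $(x,y)$ in $\R^3$. Put
\[
 v=|x'|,\qquad T=\frac{x'}v,\qquad
 \rho(p)=\int_0^{2\pi}\frac{|y'(t)|}{|p-y(t)|^2}\dd t,\qquad
 F(s,t)=\frac{\lambda\,|x(s)-y(t)|^2}{2\,|x'(s)|\,|y'(t)|}.
\]
The potential $\rho$ is smooth and positive off the image of $y$, and does
not depend on the parametrization of $y$.

\begin{lemma}\label{lem:param}
After $C^1$ changes of parameter, $x$ and $y$ are smooth regular curves,
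\begin{equation}\label{eq:marginals}
 \fint\frac{\mathrm dt}{F(s,t)}=1\quad\text{for all }s,\qquad
 \fint\frac{\mathrm ds}{F(s,t)}=1\quad\text{for all }t,
\end{equation}
and
\begin{equation}\label{eq:EL}
 \rho(x)\,v=\pi\lambda,\qquad (\rho(x)T)'=v\,\nabla\rho(x).
\end{equation}
\end{lemma}

\begin{proof}
Since $E=\int\rho(x)v\dd s$, criticality gives
$\int\bigl(v\nabla\rho(x)\cdot\xi+\rho(x)T\cdot\xi'\bigr)\dd s=0$ for all
smooth $\xi:\Sph^1\to\R^3$. As $x$ is $C^1$, the field $P=\rho(x)T$ is $C^1$
and satisfies the second equation in \eqref{eq:EL}. This equation survives
increasing $C^1$ changes of parameter. Choose the parameter so that
$\rho(x)v$ is constant, necessarily equal to $E/2\pi=\pi\lambda$. This is the
first identity in \eqref{eq:marginals}. Now $(x,P)$ solves the smooth system
\[
 x'=\pi\lambda\,P/\rho(x)^2,\qquad P'=\pi\lambda\,\nabla\rho(x)/\rho(x),
\]
so $x$ is smooth. Treat $y$ in the same way.
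\end{proof}

We keep these parameters. They are chosen symmetrically, so everything below
also holds with $x$ and $y$ interchanged. For $p\in\R^3$ set
\[
 F_p(s)=\frac{|x(s)-p|^2}{2v(s)},\qquad
 I_s(p)=\frac{p-x(s)}{F_p(s)}\quad(p\ne x(s)).
\]
The map $I_s$ is an inversion centered at $x(s)$ followed by a translation,
and
\begin{equation}\label{eq:inversion}
 |I_s(p)-I_s(q)|^2=\frac{|p-q|^2}{F_p(s)F_q(s)},\qquad
 F(s,t)=\frac{\lambda F_{y(t)}(s)}{|y'(t)|}.
\end{equation}
Thus the closed curve $t\mapsto I_s(y(t))$ has speed $\lambda/F$. By
\eqref{eq:marginals} its length is $2\pi\lambda$, and the mean of a function
$g$ with respect to its arclength is
\[
 \av{g}=\fint\frac{g(s,t)}{F(s,t)}\dd t .
\]
We center this curve at its centroid and record its second moments:
\begin{gather*}
 c(s)=\av{I_s(y)},\qquad w(s,t)=I_s(y(t))-c(s),\qquad f=w\cdot T,\\
 m(s)=\av{|w|^2},\qquad b(s)=\av{f^2},\qquad Q=m-4b .
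\end{gather*}

\begin{proposition}\label{prop:key}
For $p\neq x(s)$ and $z=I_s(p)-c(s)$,
\begin{equation}\label{eq:key}
 \frac{F_p'}{F_p}=-z\cdot T,\qquad \frac{F_p''}{F_p}=\frac{|z|^2-Q}2 .
\end{equation}
In particular, taking $p=y(t)$,
\begin{equation}\label{eq:keyF}
 \frac{\partial_sF}{F}=-f,\qquad \frac{\partial_s^2F}{F}=\frac{|w|^2-Q}2 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:inversion},
\[
 \nabla\rho(x)=\int_0^{2\pi}\frac{2(y-x)|y'|}{|x-y|^4}\dd t
 =\frac{\lambda}{2v^2}\int_0^{2\pi}\frac{I_s(y)}{F}\dd t
 =\frac{\pi\lambda\,c}{v^2}.
\]
So \eqref{eq:EL} reads $(T/v)'=c/v$, that is,
\[
 c=T'+\beta T,\qquad\text{where }\beta=-v'/v=c\cdot T.
\]
Write $I=I_s(p)$. Differentiating $F_p$ gives $F_p'=(x-p)\cdot T+\beta F_p$.
Hence $F_p'/F_p=\beta-I\cdot T=-z\cdot T$. Differentiating again, and using
$v/F_p=|I|^2/2$, we obtain
\[
 \frac{F_p''}{F_p}
 =\frac{|I|^2}2-I\cdot T'+\beta(\beta-I\cdot T)+\beta'
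 =\frac{|I|^2}2-I\cdot c+\beta^2+\beta'
 =\frac{|z|^2-q}2,
\]
where $q=|c|^2-2\beta^2-2\beta'$ does not depend on $p$. To identify $q$,
take $p=y(t)$ and differentiate the first identity in \eqref{eq:marginals}
twice:
\[
 0=\Bigl\langle 2\Bigl(\frac{\partial_sF}{F}\Bigr)^2
      -\frac{\partial_s^2F}{F}\Bigr\rangle=2b-\frac{m-q}2 .
\]
Therefore $q=m-4b=Q$.
\end{proof}

We now eliminate $w$ from \eqref{eq:keyF}. By \eqref{eq:inversion},
\begin{equation}\label{eq:chord}
 |w(s,t)-w(s,u)|^2=\frac{2K(t,u)}{F(s,t)F(s,u)},\qquad
 K(t,u)=\frac{\lambda^2|y(t)-y(u)|^2}{2|y'(t)|\,|y'(u)|},
\end{equation}
where the kernel $K\ge0$ does not depend on $s$. Take the arclength mean in
$u$. Since $\av w=0$, this gives
\begin{equation}\label{eq:D}
 D(s,t):=|w(s,t)|^2+m(s)=\frac2{F(s,t)}\fint\frac{K(t,u)}{F(s,u)^2}\dd u .
\end{equation}
Substitution into \eqref{eq:keyF} yields the scalar equation
\begin{equation}\label{eq:scalar}
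 \partial_s^2F+a(s)F=\fint\frac{K(t,u)}{F(s,u)^2}\dd u,\qquad a=m-2b .
\end{equation}

\section{The lower bound and uniform estimates for critical pairs}
\label{sec:bound}

In this section, we prove that $\lambda\ge1$. We then estimate the
coefficients of \eqref{eq:scalar} in terms of $\lambda^2-1$.

\begin{proposition}\label{prop:lower}
There is $s_0\in\Sph^1$ such that
\begin{equation}\label{eq:chain}
 1\le m(s_0)-4b(s_0)\le m(s_0)\le\lambda^2 .
\end{equation}
In particular, $E(\Gamma)\ge2\pi^2$.
\end{proposition}

\begin{proof}
The closed curve $w(s,\cdot)$ has length $2\pi\lambda$ and centroid $0$, so
Wirtinger's inequality gives $m(s)\le\lambda^2$ for every $s$. It remains to
show that $\max Q\ge1$.

Let $p=x(0)$, and let $\ell\in(0,2\pi]$ be the first positive parameter with
$x(\ell)=p$. The function $\psi=\sqrt{F_p}=|x-p|/\sqrt{2v}$ is Lipschitz on
$[0,\ell]$, smooth and positive in the interior, and zero at both ends. By
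\eqref{eq:key}, on $(0,\ell)$ we have
\[
 \frac{4\psi''}{\psi}=\frac{2F_p''}{F_p}-\Bigl(\frac{F_p'}{F_p}\Bigr)^2
 =|z|^2-(z\cdot T)^2-Q\ge-Q .
\]
Multiply by $\psi^2$ and integrate by parts; the boundary terms $\psi\psi'$
vanish. Wirtinger's inequality with Dirichlet conditions then gives
\[
 \int_0^\ell Q\psi^2\dd s\ge4\int_0^\ell(\psi')^2\dd s
 \ge\frac{4\pi^2}{\ell^2}\int_0^\ell\psi^2\dd s\ge\int_0^\ell\psi^2\dd s .
\]
Hence $Q(s_0)\ge1$ for some $s_0$.
\end{proof}

From now on we assume that
\[
 \lambda^2=1+\delta^2,\qquad 0\le\delta\le1 .
\]
The letter $C$ denotes absolute constants, and $O(\delta)$ denotes a quantity
bounded by $C\delta$, uniformly in all variables unless another norm is
named.

\begin{proposition}\label{prop:estimates}
We have
\[
 \log F=O(\delta),\qquad a=1+O(\delta),\qquad
 K(t,u)=1-\cos(t-u)+O(\delta).
\]
\end{proposition}

\begin{proof}
Put $r=(|w|^2-m)/2$. We show that $f$ and $r$ are small at $s_0$, and then
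propagate this in $s$.

\smallskip
\emph{Step 1: the curve $w(s_0,\cdot)$ is almost a unit circle.}
By \eqref{eq:chain}, $1\le m(s_0)\le1+\delta^2$ and $b(s_0)\le\delta^2/4$.
Write $w(s_0,t)=W(\tau(t))$, where $\tau(t)=\int_0^t\mathrm du/F(s_0,u)$.
Then $W:\Sph^1\to\R^3$ has mean zero and constant speed $\lambda$, and
$\fint|W|^2=m(s_0)$. Decompose
\[
 W=W_1+Z,\qquad W_1(\tau)=A\cos\tau+B\sin\tau,
\]
where $Z$ contains the frequencies $|n|\ge2$. By Parseval's identity,
$|A|^2+|B|^2\le4$ and
\[
 \frac34\fint|Z'|^2\le\fint\bigl(|W'|^2-|W|^2\bigr)
 =\lambda^2-m(s_0)\le\delta^2 .
\]
Since $Z$ has mean zero, $Z=O(\delta)$. Also
$\bigl||W_1'|-\lambda\bigr|\le|Z'|$, so the trigonometric polynomial
\[
 |W_1'|^2-1=\frac{|A|^2+|B|^2}2-1+\frac{|B|^2-|A|^2}2\cos2\tau
 -(A\cdot B)\sin2\tau
\]
is $O(\delta)$ in $L^2$. Its coefficients are therefore $O(\delta)$. Thus
$A,B$ are orthonormal up to $O(\delta)$, and
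\begin{equation}\label{eq:circle}
 W(\tau)\cdot W(\sigma)=\cos(\tau-\sigma)+O(\delta).
\end{equation}
Taking $\sigma=\tau$ gives $r(s_0,\cdot)=O(\delta)$. Parseval's identity for
$W\cdot T(s_0)$ gives $(A\cdot T(s_0))^2+(B\cdot T(s_0))^2\le2b(s_0)$, so
$f(s_0,\cdot)=O(\delta)$ as well.

\smallskip
\emph{Step 2: propagation.}
Each curve $w(s,\cdot)$ has centroid $0$ and length at most $2\sqrt2\,\pi$.
Hence $w$, $f$, $m$ and $D$ are bounded by an absolute constant. Let
$M(s)=\max_t|f(s,t)|$. By \eqref{eq:keyF}, $|\partial_s\log F|\le M$.
Differentiating \eqref{eq:D}, in which $K\ge0$, and the identity
$2m=\fint D/F\dd t$, we get
\[
 |\partial_sD|\le3MD,\qquad |m'|\le4Mm .
\]
Since $r=D/2-m$, it follows that $|\partial_sr|\le CM$. Next,
\eqref{eq:keyF} gives
\begin{equation}\label{eq:fs}
 \partial_sf=f^2-2b-r,
\end{equation}
and $b\le M^2$, so $|\partial_sf|\le CM+|r|$. Therefore the continuous
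function $N(s)=\max_t(|f|+|r|)$ satisfies
\[
 N(s)\le N(s_0)+C\int_{s_0}^sN,\qquad s_0\le s\le s_0+2\pi .
\]
By Step 1 and Gronwall's inequality, $N=O(\delta)$.

\smallskip
\emph{Step 3: conclusion.}
Now $m'=O(\delta)$ and $b=O(\delta^2)$, so $a=m(s_0)+O(\delta)=1+O(\delta)$.
By \eqref{eq:marginals}, each function $F(\cdot,t)$ takes the value $1$
somewhere. As $\partial_s\log F=O(\delta)$, we get $\log F=O(\delta)$. In
particular $\tau(t)=t+O(\delta)$, and the estimate for $K$ follows from
\eqref{eq:chord} at $s=s_0$ together with \eqref{eq:circle}.
\end{proof}

\section{Proof of the critical-value gap}\label{sec:gap}

In this section, we show that $F$ is constant when $\delta$ is small, and
deduce Theorem \ref{thm:main}.

\begin{proposition}\label{prop:rigid}
There is an absolute constant $\delta_0\in(0,1]$ such that
$\delta\le\delta_0$ implies $F\equiv1$.
\end{proposition}

\begin{proof}
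Let $\varphi=F-1$. Write $\|\cdot\|$ for the $L^2$ norm on the torus, and
$g_{jn}$ for the Fourier coefficient of a function $g$ at
$e^{\mathrm i(js+nt)}$. Equation \eqref{eq:scalar} can be rearranged as
\begin{equation}\label{eq:linear}
 \partial_s^2\varphi+\varphi-2\fint\cos(t-u)\varphi(s,u)\dd u
 =U(s)+V(t)+R(s,t),
\end{equation}
where $U(s)=-a(s)-2\fint\varphi(s,u)\dd u$, $V(t)=\fint K(t,u)\dd u$, and
\begin{align*}
 R={}&(1-a)\varphi+\fint K(t,u)\bigl(F^{-2}-1+2\varphi\bigr)(s,u)\dd u\\
 &-2\fint\bigl(K(t,u)-1+\cos(t-u)\bigr)\varphi(s,u)\dd u .
\end{align*}
By Proposition \ref{prop:estimates}, $\varphi=O(\delta)$ and
$|F^{-2}-1+2\varphi|\le C\varphi^2$. The same proposition then gives
$\|R\|\le C\delta\|\varphi\|$.

The functions $U$ and $V$ have no Fourier modes with $jn\ne0$. For such
modes, \eqref{eq:linear} and its counterpart with $x$ and $y$ interchanged
give
\[
 \bigl(1-j^2-\mathbf 1_{|n|=1}\bigr)\varphi_{jn}=R_{jn},\qquad
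 \bigl(1-n^2-\mathbf 1_{|j|=1}\bigr)\varphi_{jn}=\widetilde R_{jn},
\]
where also $\|\widetilde R\|\le C\delta\|\varphi\|$. If $|j|\ge2$, the first
multiplier is at most $-3$. If $|j|=1$, the second is $-n^2\le-1$. Hence
\[
 |\varphi_{jn}|^2\le|R_{jn}|^2+|\widetilde R_{jn}|^2\qquad(jn\ne0).
\]
If $jn=0$, then $(1/F-1)_{jn}=0$ by \eqref{eq:marginals}. Since
$1/F-1=-\varphi+\varphi^2/F$, this means $\varphi_{jn}=(\varphi^2/F)_{jn}$.
Summing over all modes, we obtain
\[
 \|\varphi\|^2\le\|R\|^2+\|\widetilde R\|^2+\|\varphi^2/F\|^2
 \le C\delta^2\|\varphi\|^2 .
\]
It suffices to choose $\delta_0$ with $C\delta_0^2<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound is Proposition \ref{prop:lower}. Put
\[
 \eps_0=2\pi^2\Bigl(\sqrt{1+\delta_0^2}-1\Bigr)<2\pi^2,
\]
and suppose that $E(\Gamma)\le2\pi^2+\eps_0$. Then $F\equiv1$ by Proposition
\ref{prop:rigid}. Hence $f\equiv0$ by \eqref{eq:keyF}, and $|w|^2\equiv m$ by
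\eqref{eq:fs}. So the regular closed curve $w(0,\cdot)$, of speed $\lambda$,
covers a round circle $S$ in the plane $T(0)^\perp$.

The M\"obius transformation $J=I_0-c(0)$ of $\R^3\cup\{\infty\}$ sends $y$ to
$w(0,\cdot)$ and leaves $F$ unchanged. Whenever $x(s)\ne x(0)$, the identity
$F=1$ therefore reads
\[
 |J(x(s))-w(0,t)|^2=2\,|(J\circ x)'(s)|\qquad\text{for all }t .
\]
Thus $J(x(s))$ is equidistant from the points of $S$. So $J\circ x$ takes its
values in the axis of $S$ together with $\infty$.

Up to a similarity, a circle and its axis are the stereographic images of the
two Hopf circles, and a rotation of $\Sph^3$ interchanges these two circles.
Hence some M\"obius transformation $\Phi$ of $\Sph^3$ satisfies
$\gamma_i(\Sph^1)\subset\Phi(h_i(\Sph^1))$ for $i=1,2$. Reflection in a
coordinate hyperplane preserves both Hopf circles, so we may take $\Phi$ to
be orientation-preserving. In the original parametrizations,
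$\gamma_i=\Phi\circ h_i\circ\theta_i$, where $\theta_i:\Sph^1\to\Sph^1$ is of
class $H^2$ with nowhere vanishing derivative. Then $\theta_i$ is a covering
of some degree $d_i\ne0$, and
\[
 2\pi^2|d_1d_2|=E(\Gamma)<4\pi^2 .
\]
So $|d_1|=|d_2|=1$, both $\theta_i$ are diffeomorphisms, and
$\Gamma\in{\rm G}\cdot\Hopf$.
\end{proof}

\begin{remark}
Combined with He's theorem, Theorem \ref{thm:main} gives a proof of Theorem
\ref{thm:AMN} without min-max theory. By \cite{He} (see Theorem~4.3 there),
the least energy of a non-split pair is attained, and minimizers are isotopic
to $\Hopf$. A minimizer thus has linking number $\pm1$, so all uniformly
close pairs are non-split. Each component then locally minimizes length in
the smooth conformal metric given by the potential of the other. Hence it is
a smooth closed geodesic, and the pair is weakly critical. Its energy is at
most $E(\Hopf)$, so Theorem \ref{thm:main} applies.
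\end{remark}

\end{document}
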